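\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Id}{\mathrm{Id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Regularization by noise without nondeterminism]{Occupation measures and regularization by noise without nondeterminism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Gaussian process with stationary increments and index $H$ restores the well-posedness of differential equations with drifts of H\"older--Besov regularity $\beta>1-\frac{1}{2H}$, the threshold known for fractional Brownian motion. Uniqueness holds path by path, and the solutions form a flow of diffeomorphisms. No form of local nondeterminism is assumed: the noise may be completely determined by its values on any short interval. The drift may also depend in a Lipschitz way on the whole path of the noise, its future included, which appears to be new even for Brownian motion. The proof combines a square root cancellation estimate for occupation measures with an induction on scales that replaces conditioning on the past. We apply the result to show the irregularity and variability of all solutions.
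\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a continuous Gaussian process with values in $\R^n$. The subject of this article is the equation
\begin{equation}\label{E:intro}
Y_t=y+\int_s^t b(\tau,Y_\tau)\,d\tau+X_t-X_s
\end{equation}
for drifts $b$ that are not Lipschitz and may be distributions. Whether the composition of $b$ with $Y$ makes sense, and whether the equation determines $Y$, depends on how evenly $Y$ distributes its time in space, that is, on its occupation measure. Hinz, T\"olle and Viitasaari \cite{HTV1,HTV2} express this principle through a condition called variability, which they use to compose paths with $BV$-functions and to solve certain systems with discontinuous coefficients. For a process with known densities their condition can be checked by a moment computation. For the solution of an equation the regularity of the occupation measure is itself unknown, and it has to be established together with existence and uniqueness.

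If $X$ is Brownian motion, then \eqref{E:intro} is well-posed for bounded measurable drifts, \cite{Zvonkin,Veretennikov}, and uniqueness even holds path by path, \cite{Davie}. For fractional Brownian motion with Hurst index $H$, Catellier and Gubinelli \cite{CG} proved path by path uniqueness for drifts of H\"older--Besov regularity
\begin{equation}\label{E:threshold}
\beta>1-\frac{1}{2H}.
\end{equation}
Time dependent drifts and flows are treated in \cite{GalGer}, smooth noises in \cite{Gerencser}, and integrable drifts in \cite{Le,BLM}. For Brownian motion and time dependent drifts the threshold \eqref{E:threshold} cannot be lowered, as shown by Hess-Childs and Rowan \cite{HR}, who also discuss other values of $H$. All proofs known to us that reach \eqref{E:threshold} use the fact that the future of the noise cannot be predicted from its past. It enters through the Markov property, through Girsanov's theorem, or through stochastic sewing combined with local nondeterminism, a notion that goes back to Berman \cite{Berman}. Purely analytic arguments ask for more regularity of $b$, for instance $\beta>2-\frac1{2H}$, and their hypotheses on the noise are again verified by local nondeterminism, \cite{GG22,GG24,HP}. Conditions of this kind also underlie the finer results on occupation measures in \cite{GH,HTV3}.

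One may ask whether unpredictability is the cause of the regularization or only a means to prove it. It does not follow from roughness. A Weierstrass series with Gaussian coefficients has increments of the same size as fractional Brownian motion, yet its restriction to an arbitrarily short interval determines the whole path, Example \ref{Ex:Weierstrass}. For such a noise every solution of \eqref{E:intro} is adapted, and conditioning on the past leaves no randomness to work with.

Our main result, Theorem \ref{T:main}, shows that unpredictability is not needed. Suppose that $X$ has stationary increments and that, for some $0<H<1$ and uniformly in unit vectors $u$,
\begin{equation}\label{E:index}
\E\langle u,X_t-X_0\rangle^2=|t|^{2H+o(1)}\quad\text{as } t\to0.
\end{equation}
Then under \eqref{E:threshold}, almost surely, equation \eqref{E:intro} has exactly one solution for every initial time and point, and the solutions form a flow of $C^1$-diffeomorphisms. A spectral version of \eqref{E:index} covers all $H>0$. Since our proof uses no filtration in time, it also allows the drift to be a functional of the entire path of the noise. We need this dependence to be Lipschitz with values in a H\"older space of some positive order, and the example of \cite{FGP} shows that no negative order would suffice. Random drifts for Brownian motion were studied in \cite{DR,Zhao} under adaptedness and Malliavin differentiability assumptions. To our knowledge, the result for anticipating drifts is new for Brownian motion as well.

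The proof has two parts. In the first we write $X$ as a sum of independent processes $Z^k$, where $Z^k$ has size roughly $2^{-k}$ and by itself averages out oscillations of wavelength $2^{-k}$ at the rate $2^{-k/(2H)}$, Theorem \ref{T:decomp}. The values of $Z^k$ at different times can satisfy many almost exact linear relations. We show, using Ramsey's theorem and Cramer's rule, that at most scales the times involved in such a relation have to move in pairs. This is enough for square root cancellation. In the second part we show by induction on $k$ that every solution is, up to an error of size roughly $2^{-k}$ in a H\"older norm of order above $\frac12$, one of polynomially many paths that are independent of $Z^k$. Young integration then transfers the averaging estimate from these paths to the solution.

The idea of comparing a solution with a path that is independent of the last piece of the noise is familiar from \cite{FP} and \cite{Le}. There `last' refers to time, here it refers to scale. The use of Young integration for averaged fields is from \cite{CG}, and the passage from a Lipschitz flow to path by path uniqueness is from \cite{Shap}. Uniqueness thresholds for equations in which the velocity field itself is random are studied in \cite{CHR}.

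Section \ref{S:prelim} contains the hypothesis on the noise and an estimate of Young type. The decomposition of the noise is constructed in Section \ref{S:occu}. In Section \ref{S:flows} we state and prove Theorem \ref{T:main}. Section \ref{S:var} contains an application to the occupation measures and the variability of solutions, Corollary \ref{C:var}.

\section{Spectral measures and Young integrals}\label{S:prelim}

Throughout, $X$ is a centered Gaussian process in $\R^n$ with stationary increments, continuous paths and $X_0=0$. Its components need not be independent. We consider it on $[0,1]$; other bounded intervals are obtained by rescaling time. For $t=(t_1,\dots,t_m)\in\R^m$ and $u=(u_1,\dots,u_m)\in(\R^n)^m$ we write
\[v_{t,u}(\lambda):=\sum_{j=1}^m e^{\ii\lambda t_j}u_j,\quad \lambda\in\R.\]
By the spectral representation, \cite{Yaglom}, there are a nonnegative definite matrix $Q$ and a measure $F$ on $\R\setminus\{0\}$ with values in the nonnegative Hermitian matrices, satisfying $F(-E)=\overline{F(E)}$ and $\int(1\wedge\lambda^2)\tr F(d\lambda)<+\infty$, such that
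\begin{equation}\label{E:spectral}
\Var\Big(\sum_j\langle u_j,X_{t_j}\rangle\Big)=\int v_{t,u}^*\,F(d\lambda)\,v_{t,u}+\Big\langle Q\sum_jt_ju_j,\sum_jt_ju_j\Big\rangle
\end{equation}
whenever $\sum_ju_j=0$. Conversely, every such pair $(F,Q)$ defines a Gaussian process with stationary increments. If $F$ is finite and $Q=0$, then \eqref{E:spectral}, required for all $u$, defines a stationary process.

\begin{definition}\label{D:index}
Let $0<H<+\infty$. We say that $X$ has \emph{spectral index $H$} if for every $\eta>0$ and all sufficiently large $R$ we have
\[\tr F(|\lambda|\geq R)\leq R^{-2H+\eta}\quad\text{and}\quad F(R\leq|\lambda|\leq R^{1+\eta})\geq R^{-2H-\eta}\,\Id.\]
\end{definition}

Only the masses of wide frequency bands are involved. Inside a band, $F$ may be singular or consist of a few atoms.

\begin{proposition}\label{P:index}
If \eqref{E:index} holds with $0<H<1$, then $X$ has spectral index $H$.
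\end{proposition}

\begin{proof}
For $|\lambda|\geq R$ the average of $|e^{\ii\lambda t}-1|^2$ over $0\leq t\leq 1/R$ is bounded below by a positive constant. Hence $\tr F(|\lambda|\geq R)\leq CR\int_0^{1/R}\E|X_t|^2dt\leq R^{-2H+o(1)}$. Summing over dyadic bands gives $\int_{|\lambda|<R}\lambda^2\tr F(d\lambda)\leq R^{2-2H+o(1)}$. For $t=R^{-1-\eta/2}$ and $|u|=1$ we split the integral in \eqref{E:spectral} at $R$ and $R^{1+\eta}$ and obtain
\[R^{-2H-H\eta+o(1)}\leq R^{-2H-\eta+o(1)}+4\langle u,F(R\leq|\lambda|\leq R^{1+\eta})u\rangle+R^{-2H-2H\eta+o(1)}.\]
The first and the last term on the right are negligible, and the claim follows.
\end{proof}

\begin{example}\label{Ex:Weierstrass}
Let $\xi_k,\xi_k'$ be independent standard Gaussian vectors in $\R^n$. The process
\[X_t=\sum_{k\geq0}2^{-kH}\big(\xi_k(\cos 2^kt-1)+\xi_k'\sin2^kt\big)\]
has spectral index $H$. For $h=2\pi2^{-N}$ the function $t\mapsto X_{t+h}-X_t$ is a trigonometric polynomial, and it determines $\xi_k,\xi_k'$ for all $k<N$. Consequently the restriction of $X$ to any interval determines the whole path. The Cameron--Martin space of $X$ consists of lacunary series, so that in general the drift in \eqref{E:intro} is not an admissible shift. Series with much sparser frequencies, such as $e^{k^2}$ with amplitudes $e^{-Hk^2}$, have spectral index $H$ too.
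\end{example}

We fix a Littlewood--Paley decomposition $f=\sum_{j\geq0}\Delta_jf$ on $\R^n$. The Fourier transform of $\Delta_0f$ is supported in $\{|\zeta|\leq2\}$, and for $j\geq1$ that of $\Delta_jf$ is supported in
\[\mathcal A_j:=\{\zeta\in\R^n:\ 2^{j-1}\leq|\zeta|\leq2^{j+1}\}.\]
Bernstein's inequality $\|\nabla^l\Delta_jf\|_\infty\leq C_l2^{jl}\|\Delta_jf\|_\infty$ will be used without mention. The H\"older--Besov space $B^\beta_{\infty,\infty}$ consists of all $f$ with $\sup_j2^{j\beta}\|\Delta_jf\|_\infty<+\infty$.

Let $\frac12<\gamma<\gamma'<1$, and let $I\subset[0,1]$ be a compact interval of length $|I|$. For functions on $I$ we write $[z]_\gamma$ for the $\gamma$-H\"older seminorm, and
\[\|z\|_\gamma:=\|z\|_\infty+[z]_\gamma,\qquad \|h\|_*:=\sup_{s\neq t}\,|t-s|^{-\gamma'}\Big|\int_s^th_\tau\,d\tau\Big|.\]
The interval will be clear from the context. We have $\|h\|_*\leq\|h\|_\infty$ and, for $s\in I$,
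\begin{equation}\label{E:primitive}
\Big\|\int_s^\cdot h_\tau\,d\tau\Big\|_\gamma\leq2|I|^{\gamma'-\gamma}\|h\|_*.
\end{equation}
The following is the basic estimate of nonlinear Young integration, \cite{CG,Galeati}.

\begin{lemma}\label{L:Young}
Let $B\subset\R^n$ be a closed ball. Let $g(t,x)$ be measurable and $C^1$ in $x$, with $g$ and $\nabla g$ bounded on $I\times B$, and put $a_l:=\sup_{x\in B}\|\nabla^lg(\cdot,x)\|_*$. If $z:I\to B$ is $\gamma$-H\"older, then
\begin{equation}\label{E:Young}
\Big|\int_s^t\big(g(\tau,z_\tau)-g(\tau,z_s)\big)d\tau\Big|\leq Ca_1[z]_\gamma|t-s|^{\gamma+\gamma'},\quad s,t\in I,
\end{equation}
with $C$ depending only on $\gamma+\gamma'$. In particular, $\|g(\cdot,z)\|_*\leq a_0+Ca_1[z]_\gamma$, and $\|hz\|_*\leq C\|h\|_*\|z\|_\gamma$ for bounded measurable matrix valued $h$.
\end{lemma}

\begin{proof}
Divide the interval between $s$ and $t$ into $2^p$ equal parts, and freeze $z$ on each part at the endpoint closer to $s$. The resulting integrals converge to $\int_s^tg(\tau,z_\tau)d\tau$. Those for $p$ and $p+1$ differ by at most $2^pa_1[z]_\gamma(2^{-p-1}|t-s|)^{\gamma+\gamma'}$, which is summable in $p$. The last claim is the case of linear $g$.
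\end{proof}

\section{Regularity of occupation measures}\label{S:occu}

The occupation measure of a path $Z$ over an interval $J$ integrates a function $f$ to $\int_Jf(Z_t)dt$. We measure its regularity by testing with functions that are localized in frequency, and we let them depend on time. A bounded measurable $f:[0,1]\times\R^n\to\mathbb C$ is called a \emph{test function of level $k$} if the Fourier transform of each $f(t,\cdot)$ is supported in $\mathcal A_k$.

\begin{theorem}\label{T:decomp}
Suppose that $X$ has spectral index $H$, and let $0<\varrho<\frac1{2H}$ and $\eta>0$. There are $\gamma_0\in(\frac12,1)$ and independent continuous Gaussian processes $Z^0,Z^1,\dots$ on $[0,1]$ such that $\sum_{k\geq0}(Z^k-Z^k_0)$ has the law of $X$ and the following holds. For every $m\geq1$ there is a constant $C$ such that
\begin{align}
\Big\|\sup_t|Z^k_t|\Big\|_{L^m(\mathbb P)}&\leq C\,2^{-k(1-\eta)},\label{E:small}\\
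\Big\|\int_Jf(t,Z^k_t)\,dt\Big\|_{L^m(\mathbb P)}&\leq C\,2^{-k\varrho}\,|J|^{\gamma_0}\,\|f\|_\infty\label{E:average}
\end{align}
for all $k\geq1$, all intervals $J\subset[0,1]$ and all test functions $f$ of level $k$.
\end{theorem}

\begin{remark}
Since $f$ may depend on $t$, estimate \eqref{E:average} is not affected if we add to $Z^k$ any path independent of it. The limiting bound $2^{-k/(2H)}|J|^{1/2}$ is the one that would hold if the contributions of time intervals of length $2^{-k/H}$ were centered and independent.
\end{remark}

To prove Theorem \ref{T:decomp} we estimate the set of times at which almost exact linear relations occur. We begin with an elementary lower bound for exponential sums in the spirit of Tur\'an's lemma.

\begin{lemma}\label{L:exp}
Let $M\geq2$ be an integer and $B\geq1$, and let $\varepsilon>0$ be sufficiently small in terms of $M$ and $B$. Suppose that $P(x)=\sum_{h=1}^q\pm e^{\ii\omega_hx}$, where $q\leq M$, $\omega_h\in[-B,B]$, and $|\omega_1-\omega_h|\geq\varepsilon$ for $h\neq1$. Then there is $x_0\in[\varepsilon^{4M+1},\varepsilon]$ such that
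\[|P(x)|\geq\varepsilon^{5M^2}\quad\text{whenever}\quad x_0\leq|x|\leq x_0/\varepsilon.\]
\end{lemma}

\begin{proof}
Constants depend on $M$ and $B$. Let $T(x)=\sum_{p<M}a_px^p$ be the Taylor polynomial of $P$ at zero, so that $|P(x)-T(x)|\leq C|x|^M$. Applying $\prod_{h\neq1}(\frac d{dx}-\ii\omega_h)$ to $P$ and evaluating at zero gives a number of modulus at least $\varepsilon^M$. Hence $\max_p|a_p|\geq c\,\varepsilon^M$.

Write $T(x)=a\prod_i(x-z_i)$, with fewer than $M$ complex roots. The intervals $[\frac12\varepsilon^{M+3h+1},2\varepsilon^{M+3h}]$, $h=1,\dots,M$, are disjoint, so one of them contains no $|z_i|$. For this $h$ let $x_0=\varepsilon^{M+3h+1}$. If $x_0\leq|x|\leq x_0/\varepsilon$, then $|x-z_i|\geq\frac13(|x|+|z_i|)$ for all $i$, and therefore
\[|T(x)|\geq3^{-M}|a|\prod_i(|x|+|z_i|)\geq3^{-M}\max_p|a_p||x|^p\geq c\,\varepsilon^M|x|^{M-1}.\]
Since $|x|\leq\varepsilon^{M+3}$, the Taylor remainder is at most half of this. It remains to use $|x|\geq\varepsilon^{4M+1}$ and $M+(4M+1)(M-1)<5M^2$.
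\end{proof}

Let $G(d\lambda):=|\lambda|^{2H}F(d\lambda)$. For $0<r<1$ and $v:\R\to\mathbb C^n$ consider the seminorm
\[N_r(v):=\Big(\int_{1\leq|\lambda|\leq1/r}v^*\,G(d\lambda)\,v\Big)^{1/2}.\]
Definition \ref{D:index} and a summation over dyadic bands give $\tr G(1\leq|\lambda|\leq R)\leq R^{o(1)}$. It follows that for fixed $\kappa>0$, all sufficiently small $r$ and $\Lambda:=\lceil r^{-\kappa}\rceil$ we have
\begin{equation}\label{E:G}
\tr G(1\leq|\lambda|\leq1/r)\leq\Lambda^2,\qquad G(R\leq|\lambda|\leq R\Lambda)\geq\Lambda^{-2}\,\Id\quad\text{for }\Lambda\leq R\leq1/r.
\end{equation}
We write $\mathcal U$ for the set of all $u\in(\R^n)^m$ with $\frac14\leq|u_j|\leq4$ for every $j$. The next lemma is the key step.

\begin{lemma}\label{L:pairs}
For every $m\geq2$ there are positive integers $A$ and $L$, depending only on $m$, with the following property. Suppose that \eqref{E:G} holds with a sufficiently large integer $\Lambda$. Let $u\in\mathcal U$ and
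\[W(u):=\{t\in\R^m:\ N_r(v_{t,u})\leq\Lambda^{-A}\}.\]
If a cube $\mathcal Q\subset\R^m$ parallel to the axes, with side length $\ell\in[r,\Lambda^{-A}]$, is divided into $\Lambda^m$ equal subcubes, then $W(u)$ meets at most $L\Lambda^{m/2}$ of them.
\end{lemma}

\begin{proof}
Put $M=m!$, $D=5M^2+3$, $A=D^{m^2}$, and $\varepsilon_g=\Lambda^{-D^g}$ for $g=0,\dots,m^2$. Constants depend only on $m$. Fix $j_0\in\{1,\dots,m\}$. We call a family of points $t^1,t^2,\dots$ in $W(u)\cap\mathcal Q$ \emph{free} if the numbers
\[d^{ll'}_{jj'}:=(t^{l'}_j-t^l_j)-(t^{l'}_{j'}-t^l_{j'})\]
satisfy $|d^{ll'}_{j_0j}|\geq\ell/\Lambda$ for all $l<l'$ and all $j\neq j_0$. We claim that a free family has fewer than $L_0=L_0(m)$ elements. Steps 1 and 2 prove this by contradiction.

\emph{Step 1: grouping the coordinates.} Color a pair $l<l'$ by the set of triples $(j,j',g)$ for which $d^{ll'}_{jj'}\geq\ell\varepsilon_g$. The number of colors depends only on $m$. By Ramsey's theorem a large enough free family contains $m$ points, which we relabel $t^1,\dots,t^m$, such that all pairs have the same color. As there are fewer than $m^2$ pairs $\{j,j'\}$, we can choose $0\leq g<m^2$ such that no $|d^{ll'}_{jj'}|$ lies in $[\ell\varepsilon_{g+1},\ell\varepsilon_g)$.

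Write $j\sim j'$ if $|d^{ll'}_{jj'}|<\ell\varepsilon_{g+1}$. This does not depend on $l<l'$, and it is an equivalence relation because $2\varepsilon_{g+1}<\varepsilon_g$. Since the family is free, $j_0$ is alone in its class. Choose representatives $j_1,\dots,j_q$ of the classes, ordered by increasing values of $t^2_j-t^1_j$. All pairs having the same color, we obtain
\begin{equation}\label{E:Monge}
d^{ll'}_{j_cj_{c'}}\geq\ell\varepsilon_g\quad\text{whenever } l<l'\text{ and } c>c'.
\end{equation}

\emph{Step 2: elimination.} For $1\leq l,c\leq q$ set $s_{lc}=t^l_{j_c}-t^1_{j_c}$ and $w_c(\lambda)=\sum_{j\sim j_c}e^{\ii\lambda t^1_j}u_j$. For $|\lambda|\leq1/\ell$ we have
\[\sum_{c=1}^qe^{\ii\lambda s_{lc}}w_c(\lambda)=v_{t^l,u}(\lambda)+O(\varepsilon_{g+1}),\quad l=1,\dots,q.\]
Let $p(\lambda)=\det(e^{\ii\lambda s_{lc}})_{l,c}$. We apply Cramer's rule to the unknown that belongs to the class of $j_0$, which is $e^{\ii\lambda t^1_{j_0}}u_{j_0}$. The cofactors are bounded scalar functions, and $N_\ell\leq N_r$. Using the first part of \eqref{E:G} we get
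\begin{equation}\label{E:upper}
N_\ell(p\,u_{j_0})\leq C(\Lambda^{-A}+\Lambda\varepsilon_{g+1})\leq C\Lambda\varepsilon_g^D.
\end{equation}

On the other hand, $p(\lambda)=\sum_\pi\sgn(\pi)e^{\ii\lambda\tau_\pi}$, where $\pi$ runs over the permutations of $\{1,\dots,q\}$ and $\tau_\pi=\sum_ls_{l\pi(l)}\in[-m\ell,m\ell]$. If $l<l'$ and $\pi(l)>\pi(l')$, then by \eqref{E:Monge} exchanging these two values increases $\tau_\pi$ by at least $\ell\varepsilon_g$. Hence $\tau_{\mathrm{id}}\geq\tau_\pi+\ell\varepsilon_g$ for all $\pi\neq\mathrm{id}$. Lemma \ref{L:exp}, applied to $P(x)=p(x/\ell)$ with $\varepsilon=\varepsilon_g$, shows that $|p|\geq\varepsilon_g^{5M^2}$ on a band $R\leq|\lambda|\leq R\Lambda$ with $R\Lambda\leq1/\ell$ and $R\geq\varepsilon_g^{4M+1}/\ell\geq\Lambda$. The second part of \eqref{E:G} gives
\[N_\ell(p\,u_{j_0})\geq\tfrac14\Lambda^{-1}\varepsilon_g^{5M^2}.\]
Together with \eqref{E:upper} this yields $1\leq C\Lambda^2\varepsilon_g^3\leq C/\Lambda$, which is false for large $\Lambda$. The claim is proved.

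\emph{Step 3: counting.} For each $j_0$ choose a maximal free family. By maximality, for every $t\in W(u)\cap\mathcal Q$ there are a member $t'$ of this family and some $j\neq j_0$ such that $|(t_{j_0}-t_j)-(t'_{j_0}-t'_j)|<\ell/\Lambda$. Thus $W(u)\cap\mathcal Q$ is covered by at most $(mL_0)^m$ sets of the form
\[\{t\in\mathcal Q:\ |t_j-t_{\iota(j)}-c_j|<\ell/\Lambda\ \text{ for } j=1,\dots,m\},\]
where $c_j\in\R$ and $\iota(j)\neq j$. The graph with edges $\{j,\iota(j)\}$ has no isolated vertex, and so it has at most $m/2$ components. Once we fix a subinterval of length $\ell/\Lambda$ for one coordinate in each component, a bounded number of subintervals remains for each of the other coordinates. Each of the above sets therefore meets at most $C\Lambda^{m/2}$ subcubes.
\end{proof}

\begin{proposition}\label{P:resonant}
Let $m\geq2$ and $a,\varepsilon>0$. There is a constant $C$ such that the sets
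\[\mathcal R_r:=\{t\in[0,1]^m:\ N_r(v_{t,u})\leq r^a\text{ for some }u\in\mathcal U\}\]
satisfy $\mathcal L^m(\mathcal R_r\cap J^m)\leq Cr^{-\varepsilon}(r|J|)^{m/2}$ for all $0<r<1$ and all intervals $J\subset[0,1]$.
\end{proposition}

\begin{proof}
We may assume that $r$ is small. Let $0<\kappa\leq a/(A+2)$ and $\Lambda=\lceil r^{-\kappa}\rceil$. Choose a $\Lambda^{-A-2}$-net in $\mathcal U$ with at most $C\Lambda^{(A+2)nm}$ points. By \eqref{E:G}, replacing $u$ by a nearest point of the net changes $N_r(v_{t,u})$ by at most $m\Lambda^{-A-1}$. Since also $r^a\leq\Lambda^{-A-1}$, the set $\mathcal R_r$ is covered by the sets $W(u)$ with $u$ in the net.

Let $K\geq0$ be the smallest integer with $|J|\Lambda^{-K}<r$, so that $K\leq1+1/\kappa$. We subdivide $J^m$ successively $K$ times, keeping only the cubes that meet $W(u)$. Lemma \ref{L:pairs} applies in every step except possibly the first $A$. Consequently
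\[\mathcal L^m(W(u)\cap J^m)\leq L^K\Lambda^{-(K-A)m/2}|J|^m\leq L^{1+1/\kappa}\Lambda^{Am/2}(r|J|)^{m/2}.\]
The total power of $\Lambda$ does not depend on $\kappa$, and the result follows if $\kappa$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:decomp}]
Let $\eta_0>0$ be small, $r_k=2^{-k(1-\eta_0)/H}$ and
\[c_k(\lambda)=\frac{(r_k|\lambda|)^{2H}}{2k^2}\,\mathbf 1_{\{1\leq|\lambda|\leq1/r_k\}},\quad k\geq1.\]
Then $\sum_kc_k\leq1$. Let $Z^k$, $k\geq1$, be stationary with spectral measure $c_kF$. Let $Z^0$ have stationary increments, $Z^0_0=0$, and the data $((1-\sum_kc_k)F,Q)$. We take these processes independent. They have continuous versions by Kolmogorov's criterion, and by \eqref{E:spectral} the sum of their increments has the required law.

We have $\E|Z^k_t|^2\leq r_k^{2H}\tr G(1\leq|\lambda|\leq1/r_k)\leq C2^{-2k(1-2\eta_0)}$, and the time derivative satisfies $\E|\dot Z^k_t|^2\leq r_k^{-2}\E|Z^k_t|^2$. From $\sup|Z|^m\leq\int_0^1(|Z|^m+m|Z|^{m-1}|\dot Z|)dt$ we obtain
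\[\E\sup_t|Z^k_t|^m\leq Cr_k^{-1}2^{-km(1-2\eta_0)}.\]
If $\eta_0\leq\eta/3$, this gives \eqref{E:small} for large $m$, and hence for all $m$.

To prove \eqref{E:average} we may assume that $m$ is even and $\|f\|_\infty\leq1$. Then
\[\E\Big|\int_Jf(t,Z^k_t)dt\Big|^m=\int_{J^m}\E\prod_{j=1}^mf_j(t_j,Z^k_{t_j})\,dt,\]
where each $f_j$ is $f$ or $\bar f$. Choose $a$ such that $r_k^a=2^{-k\eta_0/2}$, and let $\mathcal R=\mathcal R_{r_k}$. On $\mathcal R$ we bound the integrand by one. If $t\notin\mathcal R$, then for all $u\in\mathcal U$ we have
\begin{equation}\label{E:nonres}
\Var\Big(\sum_j\langle2^ku_j,Z^k_{t_j}\rangle\Big)=\frac{2^{2k\eta_0}}{2k^2}N_{r_k}(v_{t,u})^2\geq\frac{2^{k\eta_0}}{2k^2}.
\end{equation}
Let $\chi$ be a Schwartz function with Fourier transform supported in $\{\frac14\leq|\zeta|\leq4\}$ and such that convolution with $\chi_k=2^{kn}\chi(2^k\cdot)$ reproduces test functions of level $k$. The modulus of the integrand is then at most the $L^1(\R^{nm})$-norm of
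\[\Psi(y):=\E\prod_{j=1}^m\chi_k(Z^k_{t_j}-y_j).\]
Fourier inversion and \eqref{E:nonres} give $\|\Psi\|_\infty\leq C2^{knm}\exp(-2^{k\eta_0}/(4k^2))$. Moreover, $\int|y||\Psi(y)|dy\leq C$. Splitting the integral at $|y|=2^{kN}$ shows that $\|\Psi\|_{L^1}\leq C_N2^{-kN}$ for every $N$. Together with Proposition \ref{P:resonant} this yields
\[\Big\|\int_Jf(t,Z^k_t)dt\Big\|_{L^m(\mathbb P)}\leq C\,2^{k\eta_0}(r_k|J|)^{1/2}.\]
The left hand side is also at most $|J|$, and so it is at most $C(2^{2k\eta_0}r_k)^{1-\gamma_0}|J|^{\gamma_0}$ for any $\gamma_0\in(\frac12,1)$. This is \eqref{E:average} if $\gamma_0$ is close to $\frac12$ and $\eta_0$ is small.
\end{proof}

\section{Well-posedness and flows}\label{S:flows}

We consider drifts $b=b(t,x,w)$ that depend on time $t\in[0,1]$ and on a path $w\in C([0,1];\R^n)$, and that are $\R^n$-valued tempered distributions in $x$. We assume that the blocks $b_j:=\Delta_jb$, taken in $x$, are jointly measurable and satisfy
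\begin{equation}\label{E:drift}
|b_j(t,x,w)|\leq K2^{-j\beta},\qquad|b_j(t,x,w)-b_j(t,x,w')|\leq K2^{-j\delta}\|w-w'\|_\infty
\end{equation}
for all $j\geq0$ and all ar\-gu\-ments, with constants $K$, $\beta$ and $\delta$. If $b$ does not depend on $w$, then \eqref{E:drift} just means that $b(t,\cdot)$ is bounded in $B^\beta_{\infty,\infty}$, and $\delta$ is arbitrary. We write $S_kb=\sum_{j\leq k}b_j$.

\begin{definition}\label{D:solution}
Fix a realization of $X$, an interval $I\subset[0,1]$, $s\in I$ and $y\in\R^n$. A path $Y:I\to\R^n$ is a \emph{solution through $(s,y)$} if $Y-X$ is H\"older continuous of some order larger than $\frac12$ and
\[Y_t=y+\lim_{k\to\infty}\int_s^tS_kb(\tau,Y_\tau,X)\,d\tau+X_t-X_s,\quad t\in I.\]
\end{definition}

For $\beta>0$ these are exactly the continuous solutions of the integral equation in the classical sense. The following is our main result.

\begin{theorem}\label{T:main}
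Suppose that $X$ has spectral index $H\in(0,+\infty)$ and that $b$ satisfies \eqref{E:drift} with
\[\beta>1-\frac1{2H}\quad\text{and}\quad\delta>0.\]
Then the following statements hold on an event of probability one.
\begin{enumerate}
\item[(i)] Through every $(s,y)\in[0,1]\times\R^n$ there is a solution $Y^{s,y}$ on $[0,1]$. Every solution through $(s,y)$ on a subinterval is a restriction of $Y^{s,y}$.
\item[(ii)] The maps $y\mapsto Y^{s,y}_t$, $s,t\in[0,1]$, form a flow of $C^1$-diffeomorphisms of $\R^n$.
\end{enumerate}
In particular, this is the case if \eqref{E:index} holds with $0<H<1$.
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] The exceptional event depends on $b$, but not on $(s,y)$.
\item[(ii)] The proof uses only the conclusion of Theorem \ref{T:decomp}, and it uses no property of $Z^0$ other than continuity and independence of the other terms. The theorem therefore remains true if an arbitrary independent continuous process is added to $X$.
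\item[(iii)] The condition $\delta>0$ cannot be replaced by $\delta\geq\delta_0$ with any $\delta_0<0$. Following \cite{FGP}, take $b(t,x,w)=g(x-w_t)$, where $g$ is bounded, H\"older continuous of an order $\beta<1$ close to one, and such that $\dot\theta=g(\theta)$ has several solutions through a point. Then \eqref{E:drift} holds with $\delta=\beta-1$, and each of these $\theta$ gives a solution $X+\theta$.
\item[(iv)] We do not treat the endpoints $\beta=1-\frac1{2H}$ and $\delta=0$, nor processes for which only the lower bound in \eqref{E:index} is known.
\end{enumerate}
\end{remark}

\begin{example}
Let $X$ be the process from Example \ref{Ex:Weierstrass} with $H=\frac12$. Then \eqref{E:intro} is almost surely well-posed for every bounded drift that is H\"older continuous in space, of any positive order and uniformly in time. For $H<\frac12$ the drift may be a distribution of any order larger than $1-\frac1{2H}$.
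\end{example}

\begin{example}
Let $X$ be Brownian motion and $0<\beta<1$. Suppose that $g$ is a bounded Lipschitz map from $\R^n\times\R$ into the space of bounded $\beta$-H\"older vector fields on $\R^n$. Then the theorem applies to the anticipating drift $b(t,\cdot,w)=g(w_{1-t},\max_\tau|w_\tau|)$.
\end{example}

We turn to the proof of Theorem \ref{T:main}. Fix $0<\varrho<\frac1{2H}$ and $0<\eta<\frac14$ such that
\begin{equation}\label{E:param}
2\eta<\delta\quad\text{and}\quad\kappa:=\beta+\varrho-1-2\eta>2\eta.
\end{equation}
Let $Z^k$ and $\gamma_0$ be as in Theorem \ref{T:decomp}, and fix $\frac12<\gamma<\gamma'<\gamma_0$. We write
\[X^k:=Z^0+\dots+Z^k,\qquad e_k:=2^{-k(1-2\eta)},\]
and note that $\sum_{i\geq j}e_i\leq4e_j$. After replacing $b(t,x,w)$ by $b(t,x,w-w_0)$, the equation involves only the increments of the noise, so we may assume that $X=\sum_kZ^k$. This is legitimate because the assertions are properties of the path of $X$, and the image of a Borel set under a Borel map is universally measurable. From now on $C$ denotes deterministic constants.

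We look for $\theta=Y-X$ as the limit of the solutions of the ordinary differential equations
\begin{equation}\label{E:approx}
\dot\theta_t=V_k(t,\theta_t),\qquad V_k(t,x):=S_kb(t,X^k_t+x,X^k).
\end{equation}
The field $V_k$ is smooth in $x$ with bounded derivatives, and $|V_{k}|\leq K2^{(k+1)(|\beta|+1)}$. Its flow $\Phi^k_{s,t}$, $s,t\in[0,1]$, is a measurable function of $Z^0,\dots,Z^k$.

To separate the scales we define, for $1\leq j<i$, $j\geq 1$ and a path $w$,
\begin{align*}
g_{jj}(t,x)&:=b_j(t,X^j_t+x,X^{j-1}),\\
g_{ji}(t,x)&:=b_j(t,X^i_t+x,X^{j-1})-b_j(t,X^{i-1}_t+x,X^{j-1}),\\
h^w_k(t,x)&:=b_0(t,w_t+x,w)+\sum_{j=1}^k\big(b_j(t,w_t+x,w)-b_j(t,w_t+x,X^{j-1})\big).
\end{align*}
Then
\begin{equation}\label{E:split}
V_k=h_k^{X^k}+\sum_{j=1}^k\sum_{i=j}^kg_{ji},\qquad S_kb(t,X_t+x,X)=h^X_k(t,x)+\sum_{j=1}^k\sum_{i\geq j}g_{ji}(t,x).
\end{equation}

Next we introduce reference paths. For integers $j,R\geq1$ choose a deterministic finite set $\mathcal N_j^R\subset[0,1]\times\R^n$ such that every $(s,x)$ with $|x|\leq R+1$ is within distance $2^{-j}/(1+K2^{j(|\beta|+1)})$ of it. We can do so with at most $CR^n2^{Nj}$ points, where $N=(n+1)(|\beta|+2)$. Let $\Theta_j^R$ consist of the paths $t\mapsto\Phi^{j-1}_{s',t}(x')$ and the constant paths $x'$, where $(s',x')\in\mathcal N_j^R$. These paths are functions of $Z^0,\dots,Z^{j-1}$. For every $(s,x)$ with $|x|\leq R+1$, one of the paths $\vartheta$ of the first kind satisfies
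\begin{equation}\label{E:net}
|\vartheta_s-x|\leq2^{-j}.
\end{equation}

The following lemma contains all the probability that is still needed.

\begin{lemma}\label{L:good}
There are random variables $M_R\geq1$, $R\in\mathbb N$, such that almost surely $\sup_RR^{-\varepsilon}M_R<+\infty$ for every $\varepsilon>0$, and
\begin{equation}\label{E:good}
\|Z^i\|_\infty\leq M_Re_i,\qquad\|\nabla^lg_{ji}(\cdot,\vartheta+z)\|_*\leq M_R\,2^{j(l+1-\beta-\varrho)}e_i
\end{equation}
on $[0,1]$ for all $1\leq j\leq i$, $l\in\{0,1,2\}$, $\vartheta\in\Theta_j^R$ and $z\in\R^n$ with $|z|\leq8$.
\end{lemma}

\begin{proof}
Fix $j\leq i$, $l\leq3$, $z\in\R^n$ and one of the reference paths $\vartheta$, and condition on all $Z^{i'}$ with $i'\neq j$. Then the components of $\nabla^lg_{ji}(t,\vartheta_t+z)$ have the form $f(t,Z^j_t)$ with a test function $f$ of level $j$ that does not depend on $Z^j$. We have $\|f\|_\infty\leq C2^{j(l-\beta)}$ if $i=j$, and $\|f\|_\infty\leq C2^{j(l+1-\beta)}\|Z^i\|_\infty$ if $i>j$. In both cases \eqref{E:average} and \eqref{E:small} give
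\[\Big\|\int_J\nabla^lg_{ji}(t,\vartheta_t+z)dt\Big\|_{L^m(\mathbb P)}\leq C_m\,2^{j(l+1-\beta-\varrho)}e_i\,2^{-i\eta}\,|J|^{\gamma_0}.\]
Let $m$ be large. By Kolmogorov's criterion the same bound, without the factor $|J|^{\gamma_0}$, holds for the $L^m(\mathbb P)$-norm of $\|\nabla^lg_{ji}(\cdot,\vartheta+z)\|_*$. To take the supremum over $z$ we use Sobolev's inequality on cubes of side length $2^{-j}$, in the form
\[\sup_{|z|\leq8}|\psi(z)|^m\leq C2^{jn}\int_{|z|\leq8+\sqrt n}\big(|\psi|^m+2^{-jm}|\nabla\psi|^m\big)dz.\]
Let $M_R\geq1$ be the smallest number for which \eqref{E:good} holds. Summing over all indices and reference paths we obtain
\[\E M_R^m\leq C_m+C_mR^n\sum_{1\leq j\leq i}2^{(N+n)j}2^{-i\eta m}\leq C_mR^n\]
for all large $m$. Hence $\E\sum_RR^{-\varepsilon m}M_R^m<+\infty$ if $\varepsilon m>n+1$.
\end{proof}

We now fix a realization for which the conclusion of Lemma \ref{L:good} holds. We also fix $R$ and a compact interval $I\subset[0,1]$, and write $M=M_R$. A path $\theta$ on $I$ is called \emph{$j$-shadowed} if
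\[\|\theta-\vartheta\|_\gamma\leq6e_j\quad\text{for some }\vartheta\in\Theta_j^R.\]
Constant paths $x$ with $|x|\leq R$ are $j$-shadowed for every $j$. The next proposition shows that along shadowed paths the fields $V_k$ behave as if they were uniformly Lipschitz.

\begin{proposition}\label{P:key}
Let $k\geq0$, and suppose that $\theta$ and $\theta'$ are $\gamma$-H\"older paths on $I$ that are $j$-shadowed for all $1\leq j\leq k$. Then
\begin{gather}
\|\nabla^lg_{ji}(\cdot,\theta)\|_*\leq CM2^{j(l-\kappa)}e_i\quad\text{for } l\in\{0,1\},\ 1\leq j\leq k,\ i\geq j,\label{E:key1}\\
\|\nabla V_k(\cdot,\theta)\|_*\leq CM,\qquad\|V_k(\cdot,\theta)-V_k(\cdot,\theta')\|_*\leq CM\|\theta-\theta'\|_\gamma,\label{E:key2}
\end{gather}
and, if $k\geq1$,
\begin{equation}\label{E:key3}
\|V_k(\cdot,\theta)-V_{k-1}(\cdot,\theta)\|_*+\|V_k(\cdot,\theta)-S_kb(\cdot,X+\theta,X)\|_*\leq CM^2e_k.
\end{equation}
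\end{proposition}

\begin{proof}
Apply Lemma \ref{L:Young} to the field $(t,z)\mapsto\nabla^lg_{ji}(t,\vartheta_t+z)$ and the path $z=\theta-\vartheta$. By \eqref{E:good} we get
\[\|\nabla^lg_{ji}(\cdot,\theta)\|_*\leq CM2^{j(l+1-\beta-\varrho)}e_i\,(1+2^je_j).\]
Since $2^je_j=2^{2\eta j}$, this is \eqref{E:key1}. The argument also works if only $\|\theta-\vartheta\|_\gamma\leq7e_j$.

We claim that
\begin{equation}\label{E:Lip}
\|g_{ji}(\cdot,\theta)-g_{ji}(\cdot,\theta')\|_*\leq CM2^{j(1-\kappa)}e_i\,\|\theta-\theta'\|_\gamma.
\end{equation}
If $\|\theta-\theta'\|_\gamma\geq2^{-j}$, this follows from \eqref{E:key1} with $l=0$, applied to both paths. Otherwise all paths $\theta^\sigma=\theta+\sigma(\theta'-\theta)$, $0\leq\sigma\leq1$, are within $7e_j$ of one reference path. We then write the difference as $\int_0^1\nabla g_{ji}(\cdot,\theta^\sigma)(\theta-\theta')d\sigma$ and use \eqref{E:key1} with $l=1$ and the last statement of Lemma \ref{L:Young}. By \eqref{E:param} the coefficients in \eqref{E:Lip} are summable,
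\begin{equation}\label{E:sum}
\sum_{j\geq1}\sum_{i\geq j}2^{j(1-\kappa)}e_i\leq4\sum_{j\geq1}2^{-j(\kappa-2\eta)}<+\infty.
\end{equation}

It remains to consider the fields $h^w_k$. The field $h_0^{X^0}=V_0$ and its gradient are bounded by $C$. Let $k\geq1$ and $w,w'\in\{X^{k-1},X^k,X\}$. For $1\leq j\leq k$ we have $\|w-X^{j-1}\|_\infty\leq4Me_j$. By \eqref{E:drift}, the $j$-th summand of $h_k^w$ and its gradient are therefore bounded by
\begin{equation}\label{E:h}
CM2^{-j(\delta-2\eta)}.
\end{equation}
Hence $\|\nabla h^w_k\|_\infty\leq CM$. Together with \eqref{E:split}, \eqref{E:key1}, \eqref{E:Lip} and \eqref{E:sum} this proves \eqref{E:key2}. Changing $w$ first in the spatial argument and then in the last argument, we also find
\[\|h_k^w-h_k^{w'}\|_\infty\leq\Big(CM+K\sum_{j\geq0}2^{-j\delta}\Big)\|w-w'\|_\infty\leq CM^2e_k.\]
Since $h_k^{X^{k-1}}=h_{k-1}^{X^{k-1}}$, estimate \eqref{E:key3} follows from this, from \eqref{E:split}, and from \eqref{E:key1} with $l=0$, summed over $j\leq k\leq i$.
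\end{proof}

Let $T_R:=(C_0M_R^2)^{-1/(\gamma'-\gamma)}$ with a large deterministic constant $C_0$. If $|I|\leq T_R$, then \eqref{E:primitive} turns the factors $CM$ and $CM^2$ in Proposition \ref{P:key} into $\frac12$ for the corresponding primitives. We use this to show that the approximate solutions are shadowed.

\begin{proposition}\label{P:induction}
Let $|I|\leq T_R$ and $s\in I$, and write $\theta^k(x)$ for the path $t\mapsto\Phi^k_{s,t}(x)$ on $I$. For all $k\geq0$ and $|x|,|x'|\leq R+2^{-k}$ the following hold.
\begin{enumerate}
\item[(i)] For $1\leq j\leq k$ we have $\|\theta^j(x)-\theta^{j-1}(x)\|_\gamma\leq e_j$, and there is $\vartheta\in\Theta_j^R$ with $\|\theta^{j-1}(x)-\vartheta\|_\gamma\leq2e_j$.
\item[(ii)] We have $\|\theta^k(x)-\theta^k(x')\|_\gamma\leq2|x-x'|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma_k\theta:=\int_s^\cdot V_k(\tau,\theta_\tau)d\tau$, so that $\theta^k(x)$ is the unique fixed point of $x+\Gamma_k$. By \eqref{E:key2} and \eqref{E:key3}, paths that are $j$-shadowed for $1\leq j\leq k$ satisfy
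\begin{equation}\label{E:contract}
\|\Gamma_k\theta-\Gamma_k\theta'\|_\gamma\leq\tfrac12\|\theta-\theta'\|_\gamma,\qquad\|\Gamma_k\theta-\Gamma_{k-1}\theta\|_\gamma\leq\tfrac12e_k,
\end{equation}
the latter for $k\geq1$. If (i) holds for some $k$, then $\theta^k(x)$ and $\theta^k(x')$ are $j$-shadowed for $1\leq j\leq k$, and the first inequality gives (ii). It therefore suffices to prove (i), which is void for $k=0$.

Suppose that both statements hold for $k-1$, and let $|x|\leq R+2^{-k}$. Choose $\vartheta\in\Theta_k^R$ as in \eqref{E:net}. On $I$ it equals $\theta^{k-1}(\vartheta_s)$, and $|\vartheta_s|\leq R+2^{-(k-1)}$. By (ii) for $k-1$ we have $\|\theta^{k-1}(x)-\vartheta\|_\gamma\leq2\cdot2^{-k}\leq2e_k$.

Now consider the closed ball $\mathcal B=\{\theta:\|\theta-\theta^{k-1}(x)\|_\gamma\leq e_k\}$. For $1\leq j\leq k$, each of its elements is within $\sum_{i=j}^ke_i+2e_j\leq6e_j$ of a path in $\Theta_j^R$. So \eqref{E:contract} holds on $\mathcal B$, and for $\theta\in\mathcal B$ we obtain
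\[\|x+\Gamma_k\theta-\theta^{k-1}(x)\|_\gamma\leq\|\Gamma_k\theta-\Gamma_k\theta^{k-1}(x)\|_\gamma+\|(\Gamma_k-\Gamma_{k-1})\theta^{k-1}(x)\|_\gamma\leq e_k.\]
Thus $x+\Gamma_k$ is a contraction of $\mathcal B$ into itself. Its fixed point $\theta^k(x)$ lies in $\mathcal B$, which proves (i) for $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
\emph{Local existence.} Let $|I|\leq T_R$, $s\in I$ and $|x|\leq R$. By Proposition \ref{P:induction} the paths $\theta^k=\theta^k(x)$ converge in $\|\cdot\|_\gamma$, uniformly in $s$ and $x$. The limit $\theta$ is $j$-shadowed for every $j$. If $C_0\geq2K$, then $\|\theta^0-x\|_\gamma\leq1$, and so
\begin{equation}\label{E:move}
\|\theta^k-x\|_\gamma\leq1+\sum_{j\geq1}e_j\leq4.
\end{equation}
By \eqref{E:key2} and \eqref{E:key3} we have $\|V_k(\cdot,\theta^k)-S_kb(\cdot,X+\theta,X)\|_*\to0$. Hence $X+\theta$ is a solution on $I$ through $(s,X_s+x)$.

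\emph{Differentiability.} The Jacobian $\Xi^k=\nabla_x\theta^k$ solves
\[\Xi^k_t=\Id+\int_s^ta^k_\tau\,\Xi^k_\tau\,d\tau,\qquad a^k_\tau:=\nabla V_k(\tau,\theta^k_\tau).\]
By \eqref{E:key2}, Lemma \ref{L:Young} and the choice of $T_R$, the integral operator has norm at most $\frac12$ with respect to $\|\cdot\|_\gamma$. Consequently $\|\Xi^k\|_\gamma\leq2$ and $\|\Xi^k-\Xi^{k'}\|_\gamma\leq C\|a^k-a^{k'}\|_*$. Expand $a^k$ according to \eqref{E:split}, writing out the summands of $h_k^{X^k}$. Each single term converges as $k\to\infty$, uniformly in $\tau$, $s$ and $x$, because $\theta^k\to\theta$ and $X^k\to X$ uniformly. By \eqref{E:key1}, \eqref{E:sum} and \eqref{E:h} the $\|\cdot\|_*$-norms of the terms have a summable majorant that does not depend on $k$, $s$ or $x$. So $(a^k)_k$ is uniformly Cauchy in $\|\cdot\|_*$, and the Jacobians converge uniformly.

\emph{Global existence.} Lemma \ref{L:good} gives $T_R\geq c/R$ with a random $c>0$, and hence $\sum_{p\geq0}T_{R+4p}=+\infty$. By \eqref{E:move}, a trajectory of $\Phi^k$ that starts in $\{|x|\leq R\}$ remains in $\{|x|\leq R+4p\}$ during $p$ consecutive steps of lengths at most $T_R,T_{R+4},\dots$, forward or backward in time. Finitely many steps cover $[0,1]$, and their number does not depend on $k$ or on the starting time. Composing, we see that $\Phi^k_{s,t}$ converges in $C^1_{\mathrm{loc}}(\R^n)$, uniformly in $s$ and $t$, to a limit $\Phi_{s,t}$. The identity $\Phi_{t,t'}\circ\Phi_{s,t}=\Phi_{s,t'}$ passes to the limit for all $s,t,t'$, so that $\Phi_{s,t}$ is a $C^1$-diffeomorphism with inverse $\Phi_{t,s}$. For $x$ in a bounded set, the Lipschitz constants of $\Phi_{s,t}$ and the $\gamma$-H\"older norms of $t\mapsto\Phi_{s,t}(x)$ are uniformly bounded. The paths
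\[Y^{s,y}_t:=X_t+\Phi_{s,t}(y-X_s)\]
are solutions on $[0,1]$ and satisfy (ii).

\emph{Uniqueness.} Applying \eqref{E:key1} to constant paths and using \eqref{E:h}, we find
\[\|\nabla^lb_j(\cdot,X+x,X)\|_*\leq CM_R\,2^{-j(\min\{\kappa,\delta\}-2\eta)},\quad j\geq0,\ l\in\{0,1\},\ |x|\leq R.\]
In particular, $A_{t,t'}(x):=\sum_j\int_t^{t'}b_j(\tau,X_\tau+x,X)d\tau$ converges. Let $X+\tilde\theta$ be any solution on an interval containing $s$. Then $\tilde\theta$ is H\"older of some order $\gamma_1\in(\frac12,\gamma]$. We apply \eqref{E:Young}, with $\gamma_1$ in place of $\gamma$, to each block and sum over $j$. This gives
\[\tilde\theta_{t'}-\tilde\theta_t=A_{t,t'}(\tilde\theta_t)+O(|t'-t|^{\gamma_1+\gamma'}).\]
The same expansion holds for $\Phi_{t,t'}(\tilde\theta_t)-\tilde\theta_t$, uniformly in $t$. Therefore
\[\Phi_{t',s}(\tilde\theta_{t'})-\Phi_{t,s}(\tilde\theta_t)=\Phi_{t',s}(\tilde\theta_{t'})-\Phi_{t',s}\big(\Phi_{t,t'}(\tilde\theta_t)\big)=O(|t'-t|^{\gamma_1+\gamma'}).\]
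Since $\gamma_1+\gamma'>1$, the function $t\mapsto\Phi_{t,s}(\tilde\theta_t)$ is constant. This means that $\tilde\theta_t=\Phi_{s,t}(\tilde\theta_s)$. In particular, the flow depends only on the path of $X$ and not on its decomposition.
\end{proof}

\section{Variability of solutions}\label{S:var}

The proof of Theorem \ref{T:main} also gives information on the occupation measures of all solutions at once. A path $Y$ is called \emph{$\varrho$-irregular}, \cite{CG,GG24}, if there are $\gamma>\frac12$ and $C$ such that
\[\Big|\int_Je^{\ii\langle\zeta,Y_t\rangle}dt\Big|\leq C|\zeta|^{-\varrho}|J|^\gamma\]
for all $\zeta\neq0$ and all intervals $J\subset[0,1]$. For $\varphi\in BV(\R^n)$ and $s\in(0,1)$ let
\[U(x):=\int_{\R^n}|x-z|^{1-s-n}\,\|D\varphi\|(dz)\]
be the Riesz potential of order $1-s$ of the total variation of its gradient measure. If $\int_0^1U(Y_t)dt<+\infty$, then $Y$ is \emph{$(s,1)$-variable} with respect to $\varphi$ in the sense of \cite[Definition 5.1]{HTV2}. A finite measure $\nu$ is \emph{upper $d$-regular}, $0\leq d\leq n$, if $\nu(B(x,r))\leq Cr^d$ for all $x$ and all $0<r<1$.

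\begin{corollary}\label{C:var}
Let the hypotheses of Theorem \ref{T:main} hold.
\begin{enumerate}
\item[(i)] Almost surely, every solution on $[0,1]$ is $\varrho$-irregular for every $0<\varrho<\frac1{2H}$.
\item[(ii)] Suppose that $\varphi\in BV(\R^n)$, that $\|D\varphi\|$ is upper $d$-regular, and that $s\in(0,1)$ satisfies $n-1+s-d<\frac1{2H}$. Then almost surely every solution on $[0,1]$ is $(s,1)$-variable with respect to $\varphi$.
\end{enumerate}
\end{corollary}

\begin{remark}
The case $b=0$ of (i) shows that $X$ itself is $\varrho$-irregular for all $\varrho<\frac1{2H}$. In \cite{GG24} this is proved under local nondeterminism. For $H<1$ the range is optimal, in line with Berman's inequality, \cite[Section 7]{HTV2}. Indeed, $X$ is H\"older continuous of every order $\theta<H$. If $|\zeta|$ is a small multiple of $|J|^{-\theta}$, then the above integral has modulus at least $|J|/2$, and this forces $\varrho\theta\leq1-\gamma$.
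\end{remark}

\begin{example}
Let $\frac12<H<1$, and let $\varphi$ be the indicator function of a bounded Lipschitz domain, so that $d=n-1$. The drift is bounded, and so all solutions are H\"older continuous of every order $\theta<H$. By (ii) they are $(s,1)$-variable for every $s<\frac1{2H}$. According to \cite[Theorem 5.11]{HTV2}, the composition of $\varphi$ with a $\theta$-H\"older and $(s,1)$-variable path belongs to $W^{\alpha,1}(0,1)$ for all $\alpha<s\theta$. Hence, almost surely, $\varphi\circ Y\in W^{\alpha,1}(0,1)$ for all solutions $Y$ and all $\alpha<\frac12$.
\end{example}

\begin{proof}[Proof of Corollary \ref{C:var}]
Let $0<\varrho_1<\frac1{2H}$, and choose the parameters in \eqref{E:param} such that also $\varrho-3\eta\geq\varrho_1$. For each $j\geq1$ let $\mathcal E_j$ be a deterministic family of at most $C2^{Cj}$ time independent test functions of level $j$, all bounded by one. Conditioning on all $Z^i$ with $i\neq j$ and repeating the proof of Lemma \ref{L:good}, we find almost surely finite random variables $M_R'$ such that
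\[\|\nabla^lf(X+\vartheta+z)\|_*\leq M_R'\,2^{j(l-\varrho+\eta)}\]
for all $j$, $f\in\mathcal E_j$, $l\in\{0,1\}$, $\vartheta\in\Theta_j^R$ and $|z|\leq8$. For every solution $Y$, the interval $[0,1]$ is a finite union of intervals on each of which $Y-X$ is $j$-shadowed for all $j$ and some $R$. As in the proof of \eqref{E:key1}, Lemma \ref{L:Young} costs a factor $2^{2\eta j}$. We obtain
\begin{equation}\label{E:occuY}
\Big|\int_Jf(Y_t+x)\,dt\Big|\leq C_Y\,2^{-j\varrho_1}|J|^{\gamma'}\quad\text{for all } j\geq1,\ f\in\mathcal E_j,\ |x|\leq1,\ J\subset[0,1].
\end{equation}

For (i) let $\mathcal E_j$ consist of the functions $e^{\ii\langle\zeta,\cdot\rangle}$ with $\zeta$ in a $2^{-j\varrho_1}$-net of $\mathcal A_j$. Passing from an arbitrary $\zeta\in\mathcal A_j$ to a nearest point of the net changes the integral by at most $2^{-j\varrho_1}\|Y\|_\infty|J|$. The case $|\zeta|\leq1$ is trivial, so $Y$ is $\varrho_1$-irregular. We then let $\varrho_1$ tend to $\frac1{2H}$ along a sequence.

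For (ii) note that $\Delta_0U$ is bounded, and that for $j\geq1$ the block $\Delta_jU$ is the convolution of $\|D\varphi\|$ with $2^{j(n-1+s)}\psi(2^j\cdot)$ for a fixed Schwartz function $\psi$. Hence $\|\Delta_jU\|_\infty\leq C2^{j(n-1+s-d)}$. Choose $\varrho_1>n-1+s-d$, and let $\mathcal E_j$ consist of the normalized block $\Delta_jU$. By \eqref{E:occuY} the series $\sum_j\int_0^1\Delta_jU(Y_t+x)dt$ converges uniformly for $|x|\leq1$. Its sum agrees almost everywhere with the function $x\mapsto\int_0^1U(Y_t+x)dt$. This function is lower semicontinuous, and being essentially bounded near the origin, it is finite at the origin.
\end{proof}

\end{document}
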